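\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=.95in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{thmtools,thm-restate}
\usepackage[hidelinks]{hyperref}

\newcommand{\Viterbi}{\textsc{Viterbi Path}}
\newcommand{\Inference}{\textsc{Inference}}
\declaretheorem[]{theorem}
\declaretheorem[sibling=theorem]{definition}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem]{claim}
\declaretheorem[sibling=theorem]{corollary}
\declaretheorem[]{remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\begin{titlepage}
\title{Inference in Hidden Markov Models is Matrix Multiplication:\\Almost Linear Time per Observation}
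\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\thispagestyle{empty}
\begin{abstract}
The forward--backward algorithm computes the likelihood of $T$ observations, and the posterior distribution of the hidden states, in a Hidden Markov Model (HMM) with $n$ states. Like the Viterbi algorithm, it performs $T$ matrix-vector products one after another and takes $O(Tn^2)$ time.

We show that this inference problem has the complexity of a single product of an $n\times n$ matrix by an $n\times T$ matrix, up to polylogarithmic factors. This is $n^{\omega+o(1)}$ time for $T=n$, and $n^{1+\eps}$ time per observation when $T$ is a large enough polynomial in $n$. The algorithm has inverse polynomial error and makes no assumption of sparsity, low rank or rapid mixing. It works for every observation sequence if all transition probabilities are at least $2^{-\polylog n}$. It works for every HMM if the observations are drawn from that HMM. A reduction in the other direction shows that the bound is tight in both settings.

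The same framework finds the exact Viterbi path in matrix multiplication time when the transition probabilities are at least $1/\poly(n)$ and the emission scores are perturbed by Gaussian noise of size $1/\polylog n$.
\end{abstract}
\end{titlepage}

\section{Introduction}

A Hidden Markov Model (HMM) describes a Markov chain that is seen only through noisy observations, one per step. Two dynamic programs account for most of its uses~\cite{Rab89}. The \emph{forward--backward algorithm}~\cite{BPSW70,BCJR74} computes the likelihood of the observations and the posterior distribution of each hidden state. It is the inner loop of training, and it gives the decoder that makes the fewest errors on average. The \emph{Viterbi algorithm}~\cite{Vit67} computes the single most likely sequence of states. For $n$ states and $T$ observations, both take $O(Tn^2)$ time.

Each step of either algorithm multiplies the same $n\times n$ matrix by a vector. If the $T$ vectors were known in advance, we could process them all with fast matrix multiplication. But each vector is computed from the previous one. Computing the transfer matrices of segments removes this dependence~\cite{HSG21}, at the price of a full matrix product for every observation.

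Published speedups need structure or save little. There are fast algorithms for special transition matrices~\cite{FHK03} and for inputs in random order~\cite{MC11}. Segments can be processed separately when the model quickly forgets its initial state~\cite{CMR05,MMM14}. For general models, logarithmic savings are known~\cite{LMWZ09,CFR16}, and online Boolean matrix-vector multiplication saves a factor $2^{\Omega(\sqrt{\log n})}$ in some discrete cases~\cite{LW17,BT16}.

Backurs and Tzamos~\cite{BT16} explained the difficulty for the Viterbi algorithm by reductions from All-Pairs Shortest Paths and Min-Weight $k$-Clique. Alman and Vassilevska Williams~\cite{AV26} have now refuted both hypotheses, with an $O(n^{2.9995})$ algorithm for shortest paths. Their result concerns products whose factors are known in advance. It does not address the sequential dependence, which is conjectured to force quadratic time per step even for nondeterministic finite automata~\cite{BGKL24,CPRM26}.

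In this work we remove the sequential dependence for the forward--backward problem, and obtain a running time that is optimal up to polylogarithmic factors.

\paragraph{Our results and techniques}
Let $\MM(n,T)$ be the time needed to multiply an $n\times n$ matrix by an $n\times T$ matrix. Then $\MM(n,n)=n^{\omega+o(1)}$, where $\omega<2.372$~\cite{ADV25}, and $\omega\le 9/4$ has been announced~\cite{Ope26}. For every $\eps>0$ there is a $C$ such that $\MM(n,T)=\tO(Tn^{1+\eps})$ for all $T\ge n^C$~\cite{LR83}. Our first result holds for worst-case observations.

\begin{restatable}{theorem}{positive}\label{thm:positive}
Suppose that all transition probabilities are at least $\eta>0$. For every possible observation sequence and every $\delta\in(0,1/2)$, a Las Vegas algorithm computes all forward and backward variables within a factor $e^{\pm\delta}$ in expected time $\MM(n,T)\cdot\polylog\bigl(nT/(\eta\delta)\bigr)$.
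\end{restatable}

The polylogarithmic dependence on $1/\eta$ is the main point. Such a model forgets its initial state after about $1/\eta$ steps, so overlapping segments give batches of about $\eta T$ vectors. That is of no use when $\eta\le 1/T$. Theorem~\ref{thm:positive} allows $\eta$ to be so small that nothing is forgotten during the whole sequence. Adding such an $\eta$ to every transition probability has almost no effect on typical data, and so we can handle every HMM. The \Inference{} problem below asks for the likelihood, all filtering and smoothing distributions, and a sample from the posterior over paths (Definition~\ref{def:inference}).

\begin{restatable}{theorem}{general}\label{thm:general}
For every HMM and every $\delta\in(0,1/2)$, the \Inference{} problem can be solved with error $\delta$ in expected time $\MM(n,T)\cdot\polylog(nT/\delta)$, for all observation sequences outside a set that has probability at most $\delta$ under the HMM.
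\end{restatable}

Thus, on long sequences, the hidden states of any HMM can be decoded with essentially the smallest possible expected number of errors in $n^{1+\eps}$ time per observation. Neither theorem can be improved by a polynomial factor without improving matrix multiplication.

\begin{restatable}{theorem}{hardness}\label{thm:hardness}
The product of an $n\times n$ and an $n\times T$ matrix with $0/1$ entries reduces, in randomized time $\tO(n^2+nT)$, to one \Inference{} instance with $2n$ states, $O(T\log(2T))$ observations and error $1/(16n^2)$. All transition probabilities of the instance are at least $1/(4n)$, and its observations are drawn from its HMM.
\end{restatable}

Our starting point is the observation behind the nondeterministic algorithm of~\cite{BT16}: once candidates for all $T$ vectors are given, \emph{checking} them is a single matrix product. We turn checking into correcting, in three steps.
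\begin{enumerate}
\item We solve the two halves of the sequence simultaneously, starting the second half from an arbitrary vector. We then move this start vector to its correct value in $O(\log(1/\eta))$ steps, each of which changes every entry by a factor of at most $2$.
\item The effect of one such step, measured relative to the current solution, satisfies a recurrence with \emph{stochastic} matrices. We replace each row of these matrices by five random samples. The sparse recurrence can be run sequentially in $O(n)$ operations per observation. The samples and the residual error are both computed by matrix products.
\item We show that each such correction halves the error in a suitable norm. This holds for every length and every mixing time, because the variances introduced at different steps telescope.
\end{enumerate}

The first step also applies to the Viterbi algorithm. There, a small change of the start vector can only activate transitions that are nearly tied with the best one, and a little noise makes near ties rare. This gives a smoothed analysis in the sense of~\cite{ST04}.

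\begin{restatable}{theorem}{smoothed}\label{thm:smoothed}
Consider a \Viterbi{} instance whose transition costs lie in $[0,W]$. Add independent $N(0,\rho^2)$ noise to the emission cost of every state at every time. An exact Viterbi path of the perturbed instance can be computed in expected time $\tO\bigl((1+W/\rho)^3\cdot\MM(n,T)\bigr)$.
\end{restatable}

If all transition probabilities are at least $1/\poly(n)$, then $W=O(\log n)$, and noise $\rho=1/\polylog n$ gives time $\tO(\MM(n,T))$.

We do not obtain matrix multiplication time for the \emph{worst-case} Viterbi path. By~\cite{BT16}, that would find a minimum weight triangle in $n^{\omega+o(1)}$ time. We also do not handle zero transition probabilities together with adversarial observations, which includes the acceptance problem for nondeterministic automata. Corollary~\ref{cor:nfa} covers that problem when the ambiguity is bounded.

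\paragraph{Origins of the techniques}
Repeatedly correcting a Monte Carlo solution of a linear system by estimating its error goes back to Halton~\cite{Hal62}; see also~\cite{KBCP99}. The telescoping of variances along a Markov chain is the total variance argument from reinforcement learning~\cite{AMK13,SWW18}. Passing through a sequence of nearby systems, each rescaled by the previous solution, is used for stationary distributions and Perron vectors in~\cite{CKP16,AJSS19}, and scaling for shortest paths is classical~\cite{Gab85}. We sample by the method for witnesses of Boolean products~\cite{Sei95,AN96}. The rarity of near ties under noise is a standard tool of smoothed analysis~\cite{BV06}. What is new here, to our knowledge, is the combination of these tools into a reduction from HMM inference to matrix multiplication, with a contraction bound (Lemma~\ref{lem:contract}) for samples that are shared between states. We do not use the algorithm of~\cite{AV26}.

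\section{Preliminaries}

\paragraph*{Notation}
We write $[m]=\{1,\dots,m\}$, $\one$ for the all-ones vector, $J$ for the all-ones matrix and $\circ$ for the entrywise product. Inequalities and minima of vectors are entrywise. Logarithms are binary unless written $\ln$, and $\tO$ hides factors polylogarithmic in $nT$. We assume $n\ge2$. A \emph{stochastic} matrix is nonnegative and has row sums $1$.

\begin{definition}[Hidden Markov Model]
An HMM with states $[n]$ and alphabet $[\sigma]$ is a pair $(\tilde A,\tilde B)$ of stochastic matrices of sizes $n\times n$ and $n\times\sigma$. It starts in state $u_0=1$. It follows the path $U=(u_1,\dots,u_T)$ and emits the sequence $S=(s_1,\dots,s_T)$ with probability
\[
\Pr[U,S]=\prod_{t=1}^T\tilde A(u_{t-1},u_t)\,\tilde B(u_t,s_t).
\]
\end{definition}

\subsection{The Inference and Viterbi Path Problems}

We consider only sequences with $\Pr[S]>0$. The \emph{forward} and \emph{backward variables} are
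\[
\alpha_t(v)=\Pr[s_1,\dots,s_t,\ u_t=v],\qquad \beta_t(v)=\Pr[s_{t+1},\dots,s_T\mid u_t=v].
\]

\begin{definition}[Inference Problem]\label{def:inference}
Given an HMM and a sequence $S$, the \Inference{} problem with error $\delta$ asks for:
\begin{itemize}
\item the likelihood $\Pr[S]$, within a factor $e^{\pm\delta}$;
\item for every $t$, the filtering distribution $\Pr[u_t=\cdot\mid s_1,\dots,s_t]$ and the smoothing distribution $\Pr[u_t=\cdot\mid S]$, within total variation distance $\delta$;
\item a random path whose distribution is within total variation distance $\delta$ of $\Pr[U=\cdot\mid S]$.
\end{itemize}
\end{definition}

\begin{claim}\label{clm:outputs}
Given all forward and backward variables within a factor $e^{\pm\delta/(20T)}$, the \Inference{} problem can be solved with error $\delta/2$ in time $nT\polylog(nT/\delta)$.
\end{claim}
\begin{proof}
The likelihood is $\sum_v\alpha_T(v)$. The two distributions at time $t$ are proportional to $\alpha_t$ and $\alpha_t\circ\beta_t$. To sample a path, draw $u_T$ proportionally to $\alpha_T$. Then, for $t=T-1,\dots,1$, draw $u_t$ proportionally to $\alpha_t\circ\tilde A(\cdot,u_{t+1})$. With the approximate variables, each draw has probabilities within $e^{\pm\delta/(10T)}$ of the correct ones, so the probability of each path is within $e^{\pm\delta/10}$.
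\end{proof}

The claim also holds when $\tilde A$ is an arbitrary nonnegative matrix. In that case $\alpha_t$, $\beta_t$ and the likelihood are the corresponding sums of path weights, and distributions are obtained by normalizing.

\begin{definition}[Viterbi Path Problem]
Given a real $n\times n$ matrix $A$ of transition costs and vectors $c_1,\dots,c_T\in\R^n$ of emission costs, the \Viterbi{} problem asks for a path with $u_0=1$ that minimizes $\sum_{t=1}^T[A(u_{t-1},u_t)+c_t(u_t)]$.
\end{definition}

For an HMM, $A=-\log\tilde A$ and $c_t=-\log\tilde B(\cdot,s_t)$.

\paragraph{Model of computation}
We use a word RAM with $O(\log(nT))$-bit words, and we pay for all arithmetic on longer numbers. We assume that input probabilities have exponents that fit in a word, and that they can be rounded to $p$ significant bits in time $\poly(p,\log(nT))$. Outputs are floating-point numbers. Only in Section~\ref{sec:viterbi} do we also allow additions and comparisons of real costs in unit time.

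\subsection{Matrix multiplication}

In the definition of $\MM(n,T)$, entries are integers of $O(\log(nT))$ bits, and $\MM(n,T)\ge n^2+nT$. Splitting numbers into words shows that a product with $p$-bit entries takes time $\MM(n,T)\cdot\poly(p)$. We need two sampling routines.

\begin{lemma}\label{lem:witness}
Given $C\in\{0,1\}^{n\times n}$ and $x_1,\dots,x_T\in\{0,1\}^n$, let $I_t(j)=\{i:C(i,j)=x_t(i)=1\}$. In expected time $\tO(\MM(n,T))$ we can compute all sizes $|I_t(j)|$ and draw an exactly uniform element of every nonempty $I_t(j)$. The draws for different $t$ are independent.
\end{lemma}
\begin{proof}
The sizes are the entries of $C^\top[x_1,\dots,x_T]$. A \emph{trial at rate $q$} chooses, independently for each $t$, a set $Q_t\subseteq[n]$ that contains each element independently with probability $q$. Two products give, for all $t$ and $j$, the size of $I_t(j)\cap Q_t$ and the sum of its elements. If the size is $1$, the trial has found an element of $I_t(j)$.

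For $q=2^{-a}$ with $|I_t(j)|\le2^a<2|I_t(j)|$, this happens with probability at least $1/(2e)$. Run $O(\log n)$ trials for each $a=0,\dots,\lceil\log n\rceil$ and keep the first element found. By symmetry it is uniform in $I_t(j)$. If nothing is found, which has probability at most $1/n$, we list $I_t(j)$ in $O(n)$ time and draw from it directly.
\end{proof}

\begin{lemma}\label{lem:sample}
Let $P$ be an $n\times n$ matrix and $v_1,\dots,v_T$ be vectors, all with nonnegative $p$-bit integer entries, such that every $P^\top v_t$ is positive. In expected time $\tO(\MM(n,T))\cdot\poly(p)$ we can draw, for all $t$ and $j$, an index $i$ with probability exactly $P(i,j)v_t(i)/(P^\top v_t)(j)$. The draws for different $t$ are independent.
\end{lemma}
\begin{proof}
Let $I_t^{a,b}(j)$ be the set of $i$ for which bit $a$ of $P(i,j)$ and bit $b$ of $v_t(i)$ are both $1$. Then $P(i,j)v_t(i)$ is the sum of $2^{a+b}$ over the pairs $(a,b)$ with $i\in I_t^{a,b}(j)$. Apply Lemma~\ref{lem:witness} to each of the $p^2$ pairs. For every $t$ and $j$, choose a pair with probability proportional to $2^{a+b}|I_t^{a,b}(j)|$ and output the element drawn from that set.
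\end{proof}

Draws with the same $t$ and different $j$ are correlated. Our analysis allows any such correlation.

\section{A faster forward--backward algorithm}

\positive*

We prove a statement that does not require a stochastic matrix.

\begin{theorem}\label{thm:chain}
Let $P\in[\eta,1]^{n\times n}$, let $b_1,\dots,b_T\in\R^n$ be nonnegative and nonzero, and let $\delta\in(0,1/2)$. Define
\[
M_tx=P^\top(b_t\circ x),\qquad f_0=\one,\qquad f_t=M_tf_{t-1}.
\]
A Las Vegas algorithm computes all entries of $f_1,\dots,f_T$ within a factor $e^{\pm\delta}$ in expected time $\MM(n,T)\cdot\polylog\bigl(nT/(\eta\delta)\bigr)$.
\end{theorem}

To deduce Theorem~\ref{thm:positive}, take $P=\tilde A$, $b_1=\tilde A(1,\cdot)\circ\tilde B(\cdot,s_1)$ and $b_t=\tilde B(\cdot,s_t)$ for $t>1$. Then $\alpha_t=b_t\circ f_{t-1}$. The backward variables satisfy $\beta_T=\one$ and $\beta_{t-1}=\tilde A(\tilde B(\cdot,s_t)\circ\beta_t)$. This is the same recurrence with $P=\tilde A^\top$ and time reversed.

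\subsection{Correcting a stochastic recurrence}

Fix stochastic $n\times n$ matrices $R_1,\dots,R_L$. We want vectors with $h_s=R_sh_{s-1}$ for a given $h_0$. A candidate $h=(h_0,\dots,h_L)$ has the \emph{residual} $r=(r_1,\dots,r_L)$, where $r_s=R_sh_{s-1}-h_s$.

We measure residuals along a Markov chain that runs backwards in time. For $t\in[L]$ and $j\in[n]$, let $X_t=j$ and draw $X_{s-1}$ from the row $R_s(X_s,\cdot)$ for $s=t,\dots,1$. Define the seminorm
\[
\|r\|_{t,j}=\Bigl(\E_X\Bigl[\Bigl(\sum_{s=1}^t r_s(X_s)\Bigr)^2\Bigr]\Bigr)^{1/2}.
\]
For a vector $x$, let $V_s[x](i)$ be the variance of $x(I)$ when $I$ is drawn from $R_s(i,\cdot)$.

\begin{claim}\label{clm:variance}
If $z_0=0$ and $z_s=R_sz_{s-1}+r_s$ for all $s$, then
\[
\|r\|_{t,j}^2=z_t(j)^2+\sum_{s=1}^t\E_X\,V_s[z_{s-1}](X_s).
\]
Consequently, $\max_{t,j}|r_t(j)|\le2\max_{t,j}\|r\|_{t,j}$ for every $r$.
\end{claim}
\begin{proof}
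Substituting $r_s=z_s-R_sz_{s-1}$ and using $z_0=0$ gives
\[
\sum_{s=1}^tr_s(X_s)=z_t(j)+\sum_{s=1}^t\bigl[z_{s-1}(X_{s-1})-(R_sz_{s-1})(X_s)\bigr].
\]
Conditioned on $X_t,\dots,X_s$, the $s$-th bracket has mean $0$ and variance $V_s[z_{s-1}](X_s)$. So the brackets are martingale differences as $s$ decreases, and the identity follows. It implies $|z_t(j)|\le\|r\|_{t,j}$. The last statement follows from $r_t=z_t-R_tz_{t-1}$.
\end{proof}

Adding this $z$ to $h$ would give the exact solution, but $z$ is as hard to compute as the solution itself. We use a sparse version instead. A \emph{$k$-sample} of $R_s$ is a random stochastic matrix $\hat R_s$ whose row $i$ is the empirical distribution of $k$ independent draws from $R_s(i,\cdot)$. Different rows may depend on each other.

\begin{lemma}\label{lem:contract}
Let $k\ge2$ and let $\hat R_1,\dots,\hat R_L$ be independent $k$-samples of $R_1,\dots,R_L$. Fix a candidate $h$ with residual $r$, and put
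\begin{equation}\label{eq:sparse}
z_0=0,\qquad z_s=\hat R_sz_{s-1}+r_s.
\end{equation}
Then the residual $r'$ of $h+z$ satisfies $\E\|r'\|_{t,j}^2\le\|r\|_{t,j}^2/(k-1)$ for all $t$ and $j$.
\end{lemma}
\begin{proof}
The new residual is
\[
r'_s=r_s+R_sz_{s-1}-z_s=(R_s-\hat R_s)z_{s-1}.
\]
The vectors $z_{s-1}$ and $r'_1,\dots,r'_{s-1}$ are determined by $\hat R_1,\dots,\hat R_{s-1}$. Conditioned on these matrices, $r'_s(i)$ has mean $0$ and variance $V_s[z_{s-1}](i)/k$.

The chain $X$ in the seminorm is independent of the samples. For any fixed trajectory $X$, the terms $r'_s(X_s)$ are therefore martingale differences as $s$ \emph{increases}. Only one row of each $\hat R_s$ is involved. Averaging over $X$,
\begin{equation}\label{eq:first}
\E\|r'\|_{t,j}^2=\frac1k\,\E\sum_{s=1}^t\E_X\,V_s[z_{s-1}](X_s).
\end{equation}
Next, for every outcome of the samples we have $z_s=R_sz_{s-1}+(r_s-r'_s)$. By Claim~\ref{clm:variance}, the sum in~\eqref{eq:first} is at most $\|r-r'\|_{t,j}^2$. Since $r$ is fixed and $\E r'=0$, we get
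\[
k\,\E\|r'\|_{t,j}^2\le\E\|r-r'\|_{t,j}^2=\|r\|_{t,j}^2+\E\|r'\|_{t,j}^2.
\]
Rearranging proves the lemma.
\end{proof}

\subsection{Changing the start vector}

We return to Theorem~\ref{thm:chain}. Set
\[
K=\lceil\log(4/\eta)\rceil,\qquad H=\lceil\log T\rceil,\qquad \eps=\frac{\delta}{4T(1+3KH)},
\]
and let $\gamma$ be the largest power of two that is at most $\eps\eta^2/(48nT^3)$. A \emph{float} has a binary exponent and $\log(1/\gamma)+2$ significant bits, so rounding a positive number to a float changes it by a factor within $e^{\pm\gamma}$. Until the end of this section, a number is \emph{short} if it has $\polylog(nT/(\eta\delta))$ bits.

\paragraph{Rounding the input}
Scale each $b_t$ by a power of two so that its largest entry is in $(1/2,1]$. This only shifts the exponents of the output. Then round the entries of $P$ and of every $b_t$ up to multiples of $\gamma$.

For each exact vector $f_{t-1}$, the ratio of any two entries is at most $1/\eta$. Rounding therefore changes each entry of $M_tf_{t-1}$ by a factor between $1$ and $(1+\gamma/\eta)(1+2n\gamma/\eta^2)\le e^{3n\gamma/\eta^2}$. The maps $M_t$ are linear and nonnegative, so these factors multiply over time, to at most $e^{3nT\gamma/\eta^2}\le e^{\delta/2}$. From now on the input is rounded, and it suffices to achieve a factor $e^{\pm\delta/2}$.

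\paragraph{Tables}
A \emph{block} is an interval of $[T]$. Inside a block we number the steps $1,\dots,L$. A \emph{table} for the block is a sequence $g=(g_0,\dots,g_L)$ of positive vectors of floats, and $g_0$ is its \emph{start vector}. Its \emph{defect} is
\[
\max_{s\in[L],\,j\in[n]}\ \Bigl|\ln\frac{g_s(j)}{(M_sg_{s-1})(j)}\Bigr|.
\]
Multiplying a table by a constant preserves its defect. If the defect is at most $1/4$ and $s\ge1$, then the ratio of any two entries of $g_s$ is at most $e^{1/2}/\eta<2/\eta$. Our start vectors will have entries in $[1,4/\eta]$. So each vector in our tables is a power of two times a vector of short integers.

\begin{lemma}\label{lem:update}
Suppose we are given disjoint blocks. Each has a table $g$ of defect at most $1/4$ and a vector $a$ of floats with $\one\le g_0\le a\le 2g_0$ and $a\le(4/\eta)\one$. In total expected time $\MM(n,T)\cdot\polylog(nT/(\eta\delta))$ we can compute, for every block, a table with start vector $a$ whose defect exceeds that of $g$ by at most $3\eps$.
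\end{lemma}
\begin{proof}
In each block, define the stochastic matrices
\[
R_s(j,i)=\frac{P(i,j)\,b_s(i)\,g_{s-1}(i)}{(M_sg_{s-1})(j)}.
\]
They are never written down. Up to a power of two, $b_s\circ g_{s-1}$ is a vector of short integers. The blocks have total length at most $T$. Hence two matrix products apply every $R_s$, in all blocks, to a given vector of short numbers; they give the exact numerators and denominators. Five calls to Lemma~\ref{lem:sample} give independent $5$-samples of all the $R_s$.

Let $h_0\in[1,2]^n$ be the entrywise ratio $a/g_0$, rounded to multiples of $\gamma$. Start with $h_s=h_0$ for all $s$. Perform the following round $m=\lceil\log(6nT^2/\eps)\rceil$ times, in all blocks together:
\begin{itemize}
\item[--] Compute the residual of $h$, rounded to multiples of $\gamma$.
\item[--] Draw fresh $5$-samples $\hat R_s$.
\item[--] Evaluate~\eqref{eq:sparse} step by step, rounding to multiples of $\gamma$ after each step, and add the result to $h$.
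\end{itemize}
Then test exactly whether all entries of the residual have absolute value at most $\eps$. If not, start again. If so, output $g'_0=a$ and $g'_s=g_s\circ h_s$ for $s\ge1$, rounded to floats.

\paragraph{Correctness of the update}
The definition of $R_s$ gives $M_s(g_{s-1}\circ h_{s-1})=(M_sg_{s-1})\circ(R_sh_{s-1})$. Therefore
\[
\frac{g_s(j)h_s(j)}{(M_s(g_{s-1}\circ h_{s-1}))(j)}=\frac{g_s(j)}{(M_sg_{s-1})(j)}\cdot\frac{h_s(j)}{(R_sh_{s-1})(j)}.
\]
If the test passes, induction gives $h_s\ge(1-s\eps)\one\ge\one/2$. The numerator and denominator of the last fraction are then at least $1/2$ and differ by at most $\eps$, so the fraction lies within $e^{\pm2\eps}$. Each $g'_s$, including $g'_0$, is within $e^{\pm\gamma}$ of $g_s\circ h_s$. The defect grows by at most $2\eps+2\gamma\le3\eps$.

\paragraph{Runtime of the update}
We first show that the test passes with probability at least $1/2$. Fix a block and a pair $(t,j)$. Let $N_\ell=(\E\|r\|_{t,j}^2)^{1/2}$, where $r$ is the exact residual after $\ell$ rounds. Initially all entries of $r$ lie in $[-1,1]$, so $N_0\le T$.

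Since the $\hat R_s$ are stochastic, the computed correction differs from the exact solution of~\eqref{eq:sparse} by at most $2\gamma T$ in each entry. This changes each entry of the new residual by at most $4\gamma T$, and its seminorm by at most $4\gamma T^2$. Apply Lemma~\ref{lem:contract} with $k=5$, conditioned on the earlier rounds. By the triangle inequality, $N_\ell\le N_{\ell-1}/2+4\gamma T^2$. Thus
\[
N_m\le2^{-m}T+8\gamma T^2\le\frac{\eps}{3nT}.
\]
There are at most $nT$ pairs $(t,j)$ in all blocks together. By Markov's inequality, the probability that some $\|r\|_{t,j}$ exceeds $\eps/2$ is at most $nT\cdot4/(9n^2T^2)<1/2$. Otherwise the test passes, by Claim~\ref{clm:variance}.

In each round, $\max(1,\max_{s,j}|h_s(j)|)$ grows by a factor of at most $5T$. So all numbers have $O(m\log(5T)+\log(1/\gamma))$ bits and are short, whatever the random choices. A round consists of $O(1)$ matrix products, five calls to Lemma~\ref{lem:sample} and $O(nT)$ further operations. This gives the stated bound.
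\end{proof}

\subsection{The algorithm}

For $\ell=0,\dots,H$, the blocks of \emph{level} $\ell$ are the nonempty sets $[T]\cap(q2^\ell,(q+1)2^\ell]$ with integer $q\ge0$. For every block of every level we compute a table with start vector $\one$.

At level $0$ the tables are $(\one,M_t\one)$, rounded to floats. One matrix product gives all of them.

A block of level $\ell+1$ consists of a left block and possibly a right block of level $\ell$. If there is no right block, we keep the table. Otherwise we do the following:
\begin{itemize}
\item[--] Write the last vector of the left table as $c\cdot a$, where $c$ is a power of two and the smallest entry of $a$ lies in $[1,2)$. All entries of $a$ lie in $[1,4/\eta]$.
\item[--] Put $a^{(q)}=\min(a,2^q\one)$. Then $a^{(0)}=\one$, $a^{(K)}=a$ and $a^{(q-1)}\le a^{(q)}\le2a^{(q-1)}$.
\item[--] For $q=1,\dots,K$, change the start vector of the right table from $a^{(q-1)}$ to $a^{(q)}$ by Lemma~\ref{lem:update}.
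\item[--] Multiply the right table by $c$ and append it to the left table.
\end{itemize}
For each $q$, one call to Lemma~\ref{lem:update} handles all right blocks of the level. We output the table of level $H$.

\paragraph{Correctness of the algorithm}
The two tables agree exactly where they are joined. By induction, the tables of level $\ell$ have defect at most $(1+3K\ell)\eps$. Every defect that occurs is therefore at most $\delta/(4T)\le1/4$, as Lemma~\ref{lem:update} requires. The final table starts at $f_0$, and the maps $M_t$ are linear and nonnegative. Hence its $t$-th vector is within $e^{\pm t\delta/(4T)}$ of $f_t$.

\paragraph{Runtime of the algorithm}
We make $KH$ calls to Lemma~\ref{lem:update}, and $O(nTKH)$ other operations on short numbers. This proves Theorem~\ref{thm:chain}, and with it Theorem~\ref{thm:positive}.\qed

\section{Inference in arbitrary HMMs}

We now allow transition probabilities that are zero or arbitrarily small.

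\general*

\begin{proof}
Let $\eta=\delta^2/(8nT^2)$ and replace $\tilde A$ by $\tilde A+\eta J$. We solve the \Inference{} problem for these weights with error $\delta/2$. To do so, apply Theorem~\ref{thm:chain} to $(\tilde A+\eta J)/2$ and its transpose, correct the exponents of the output, and use Claim~\ref{clm:outputs}. This takes the stated time for every $S$.

It remains to compare the two models. Let $Z_t=\Pr[s_1,\dots,s_t]$, and let $Z'_t$ be the same sum of path weights with $\tilde A+\eta J$ in place of $\tilde A$. No path weight decreases, so $Z'_t\ge Z_t$. Summed over all sequences of length $t$, the values $Z_t$ give $1$ and the values $Z'_t$ give $(1+n\eta)^t$. Thus, for $S$ drawn from the HMM,
\[
\E\Bigl[\frac{Z'_t}{Z_t}-1\Bigr]=\sum_{s_1,\dots,s_t\,:\,Z_t>0}(Z'_t-Z_t)\le(1+n\eta)^t-1\le2nT\eta=\frac{\delta^2}{4T}.
\]
By Markov's inequality and a union bound, with probability at least $1-\delta$ we have $Z'_t\le(1+\delta/4)Z_t$ for all $t$.

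Fix such a sequence. The two likelihoods are within a factor $e^{\delta/4}$. The new posterior probability of each path of length $t$, given $s_1,\dots,s_t$, is at least $Z_t/Z'_t$ times the old one. So the two posteriors are within total variation distance $\delta/4$. The filtering and smoothing distributions are marginals of these posteriors, and the total error is at most $\delta$.
\end{proof}

\begin{remark}
The expected transition counts used by the Baum--Welch algorithm are the entries of $\tilde A\circ\sum_{t<T}\alpha_t(\tilde B(\cdot,s_{t+1})\circ\beta_{t+1})^\top/\Pr[S]$, apart from the first step. The sum is one product of an $n\times T$ and a $T\times n$ matrix, which has the same exponent as $\MM(n,T)$. So our bounds extend to an iteration of training.
\end{remark}

The same perturbation gives an exact worst-case result for automata. Chistikov et al.~\cite{CPRM26} discuss evidence that acceptance may need quadratic time per letter already when the number of runs is polynomial. The next corollary shows that a polynomial bound on every factor of the word is enough for matrix multiplication time.

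\begin{corollary}\label{cor:nfa}
Suppose we are given a nondeterministic automaton with $n$ states over a fixed alphabet, a word of length $T$, and a number $D\ge n$ such that each factor of the word labels at most $D$ paths of the automaton. The number of accepting runs can be computed exactly in expected time $\MM(n,T)\cdot\polylog(nTD)$.
\end{corollary}
\begin{proof}
Append an end marker $s_{T+1}$ to the word. Use as states the $O(n)$ pairs $(q,a)$ of an automaton state and a letter. Let $P_0((q,a),(q',a'))=1$ if $q'$ is an $a$-successor of $q$, and $0$ otherwise. Let $b_t(q,a)=1$ if $a=s_t$, where we also require $q$ to be initial for $t=1$ and final for $t=T+1$. All other entries are $0$, and if some $b_t$ vanishes the answer is $0$. With $P=P_0$, the number of accepting runs is $b_{T+1}^\top f_T$.

Now take $P=P_0+\eta J$ with $\eta=1/(8TD^2)$ and expand the product. A term that uses $\eta J$ at $k$ steps splits into $k+1$ paths labeled by factors of the word. So the value increases by at most $\sum_{k\ge1}(T\eta)^kD^{k+1}\le1/4$. The value is at most $D+1/4$. Theorem~\ref{thm:chain}, applied to $P/2$ with $\delta=1/(8D)$, computes it with additive error less than $1/4$, and we round to the nearest integer.
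\end{proof}

\section{Hardness of \Inference}

\hardness*

\paragraph{Reduction}
Let $C\in\{0,1\}^{n\times n}$ and $X\in\{0,1\}^{n\times T}$. We compute $C^\top X$ using an HMM with $n$ \emph{left} and $n$ \emph{right} states, and with alphabet $[T]\cup\{\bot,\#\}$.
\begin{itemize}
\item A right state moves to a uniformly random state.
\item Left state $i$ moves to right state $j$ with probability $(1+C(i,j))/(4n)$. The remaining probability, which is at least $1/2$, is spread uniformly over the left states.
\item Right states emit $\bot$. Left state $i$ emits each $t\in[T]$ with probability $(1+X(i,t))/(2T)$, and emits $\#$ with the remaining probability.
\end{itemize}
We draw $3\lceil64T\ln(10T)\rceil$ observations from this HMM.

\paragraph{Correctness of the reduction}
From any state, the next three observations are $\bot,t,\bot$ with probability at least $\frac14\cdot\frac12\cdot\frac1{2T}\cdot\frac14=\frac1{64T}$. So, with probability at least $9/10$, this pattern occurs for every $t\in[T]$.

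After the first $\bot$ of the pattern, the next state is uniform whatever happened before. The filtering distribution at the end of the pattern therefore gives right state $j$ a probability proportional to the integer
\[
Y(j,t)=\sum_{i=1}^n(1+C(i,j))(1+X(i,t)).
\]
The normalizing constant $\sum_jY(j,t)$ is at most $4n^2$, and we compute it in $O(n)$ time from the row sums of $C$. Error $1/(16n^2)$ in the distribution thus determines each $Y(j,t)$ by rounding. Subtracting $n+\sum_iC(i,j)+\sum_iX(i,t)$ gives $(C^\top X)(j,t)$.\qed

\medskip
Products of $O(\log(nT))$-bit integer matrices reduce to polylogarithmically many $0/1$ products. So the bounds of Theorems~\ref{thm:positive} and~\ref{thm:general} are optimal up to polylogarithmic factors and the use of randomness.

\section{A faster \Viterbi{} algorithm for perturbed instances}\label{sec:viterbi}

\smoothed*

Let $c_t$ denote the perturbed emission costs, with the row $A(1,\cdot)$ added to $c_1$. It suffices to compute the vectors
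\begin{equation}\label{eq:viterbi}
d_0=0,\qquad d_t(j)=\min_i\bigl(d_{t-1}(i)+c_t(i)+A(i,j)\bigr).
\end{equation}
Indeed, an optimal path ends in a state minimizing $d_{T-1}+c_T$, and each earlier state is found by evaluating one minimum of~\eqref{eq:viterbi} in $O(n)$ time.

For a vector $v$ and a state $j$, call $i$ \emph{$\Delta$-tight for $(v,j)$} if $v(i)+A(i,j)$ exceeds $\min_{i'}(v(i')+A(i',j))$ by at most $\Delta$. We first show that tight indices can be listed by matrix products, and then that noise makes them few.

\begin{lemma}\label{lem:list}
Let $v_1,\dots,v_T\in\R^n$, $\Delta>0$ and $k=O(\log n)$. Call $(t,j)$ \emph{crowded} if more than $k$ indices are $4\Delta$-tight for $(v_t,j)$. We can list the $\Delta$-tight indices for all $(v_t,j)$ in expected time $\tO((1+W/\Delta)^2\MM(n,T))$, plus $O(n)$ for each crowded pair.
\end{lemma}
\begin{proof}
Shift each $v_t$ so that its minimum is $0$. For integers $0\le a,b\le W/\Delta+1$, let
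\[
I^{a,b}_t(j)=\{i:\lfloor A(i,j)/\Delta\rfloor=a,\ \lfloor v_t(i)/\Delta\rfloor=b\}.
\]
Lemma~\ref{lem:witness} gives the sizes of these sets. Fix $(t,j)$ and let $\mu=\min_i(v_t(i)+A(i,j))$. Since $\mu\le W$, every $\Delta$-tight index has $v_t(i)\le W+\Delta$ and belongs to one of the sets.

Let $m$ be the smallest $a+b$ with a nonempty set. Then $m\Delta\le\mu<(m+2)\Delta$. The \emph{candidates} are the members of the sets with $a+b\le m+2$. Every $\Delta$-tight index has value less than $(m+3)\Delta$, so it is a candidate. Every candidate has value less than $(m+4)\Delta$, so it is $4\Delta$-tight.

Draw $\lceil k\ln(nk)\rceil$ independent samples from each set by Lemma~\ref{lem:witness}. If $(t,j)$ is not crowded, the samples contain all candidates with probability at least $1-1/n$. We know the number of candidates, so we can tell whether this happened. If it did, we keep the $\Delta$-tight ones. Otherwise we scan all $n$ indices.
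\end{proof}

\begin{claim}\label{clm:ties}
Let $\Lambda=\sqrt{2\ln n}$ and $\lambda=\log(2n)$. Fix $y_1,\dots,y_n\in\R$ and let $\xi_1,\dots,\xi_n$ be independent standard Gaussians. With probability at least $1-1/n$, at most $60\lambda$ of the values $y_i+\xi_i$ are within $1/\Lambda$ of their minimum.
\end{claim}
\begin{proof}
Let $\varphi$ and $\Phi$ be the Gaussian density and distribution function, and put $\theta=1/\Lambda$. For $u\ge-\Lambda-\theta$ we have $\varphi(u+\theta)\le e^{(\Lambda+\theta)\theta}\varphi(u)\le e^2\varphi(u)$. Integrating, for every $x$,
\[
\Phi(x+\theta)\le\Phi(-\Lambda)+e^2\Phi(x)\le1/n+e^2\Phi(x).
\]
We may assume $n>60\lambda$. Choose $x$ with $\sum_i\Phi(x-y_i)=\lambda$. The minimum exceeds $x$ with probability at most $e^{-\lambda}\le1/(2n)$. The number of values that are at most $x+\theta$ is a sum of independent indicators with mean at most $1+e^2\lambda\le9\lambda$. By a Chernoff bound, it exceeds $60\lambda$ with probability at most $2^{-60\lambda}\le1/(2n)$.
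\end{proof}

\paragraph{The algorithm}
Set $\Delta=\rho/(4\Lambda)$ and $k=\lceil60\lambda\rceil$. We use the same blocks and levels as before. A table is now an exact solution of the recurrence in~\eqref{eq:viterbi} on a block, and we compute for every block the table with start vector $0$. At level $0$, one call to Lemma~\ref{lem:list} with $v_t=c_t$ gives all tables.

To join two tables, write the last vector of the left table as $c\one+a$, where $a$ has minimum $0$. All transition costs lie in $[0,W]$, so $a\le W\one$. Move the start vector of the right table from $0$ to $a$ through the vectors $\min(a,q\Delta\one)$, for $q=1,\dots,\lceil W/\Delta\rceil$. Then add $c$ to the right table and append it to the left one.

Each move has a table $d$ and a new start vector with $d_0\le d'_0\le d_0+\Delta\one$. It is done as follows, in all right blocks of the level together:
\begin{itemize}
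\item[--] Use Lemma~\ref{lem:list} to list the $\Delta$-tight indices for all pairs $(d_{t-1}+c_t,j)$.
\item[--] Compute the new table $d'$ step by step, taking each minimum over the listed indices only.
\end{itemize}

\paragraph{Correctness of the algorithm}
Let $d'$ be the true table for the new start vector. The recurrence is monotone and commutes with adding a constant, so $d_t\le d'_t\le d_t+\Delta\one$ for all $t$. If $i$ attains the minimum that defines $d'_t(j)$, then
\[
d_{t-1}(i)+c_t(i)+A(i,j)\le d'_{t-1}(i)+c_t(i)+A(i,j)=d'_t(j)\le d_t(j)+\Delta.
\]
So $i$ is listed. By induction, the algorithm computes $d'$ exactly.

\paragraph{Runtime of the algorithm}
In every table that occurs, including the intermediate ones, the vector preceding step $t$ is determined by the noise at times before $t$. This is because the start vector of a right block depends only on earlier steps. Condition on this earlier noise. For fixed $j$, the values $d_{t-1}(i)+c_t(i)+A(i,j)$ are then fixed numbers plus independent $N(0,\rho^2)$ variables. Since $4\Delta=\rho/\Lambda$, Claim~\ref{clm:ties} shows that each pair $(t,j)$ is crowded with probability at most $1/n$.

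Thus crowded pairs cost $O(nT)$ in expectation per call, and the lists have expected total length $O(knT)$. The step-by-step computation is linear in this length. There are $1+\lceil\log T\rceil\lceil W/\Delta\rceil$ calls to Lemma~\ref{lem:list}, and $W/\Delta=O((W/\rho)\sqrt{\log n})$. Theorem~\ref{thm:smoothed} follows.\qed

\end{document}
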